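\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\tE}{{}^\theta\mathbf{E}}
\newcommand{\tG}{{}^\theta\mathbf{G}}
\newcommand{\tD}{{}^\theta\!\Delta}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\vo}{out}
\DeclareMathOperator{\vi}{in}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Lie}{Lie}

\title{Kac's theorem for quivers with an involution}
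\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kac proved that the dimension vectors of the indecomposable representations of a quiver are the positive roots of a root system. We prove the corresponding theorem for orthogonal and symplectic representations of an arbitrary quiver with an arrow-reversing involution, over an algebraically closed field of characteristic $\ne2$. These representations are finite systems of linear maps and bilinear, symmetric or skew-symmetric forms, and the result was known in finite and tame type. As in Enomoto's construction of symmetric crystals, we use a Fourier transform to change the orientation at a vertex and then stratify by ranks there. Our Fourier transform has coefficients of characteristic $2$, which allows it to detect indecomposability.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
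Let $Q$ be a finite quiver with vertex set $I$, and let $\kk$ be an algebraically closed field. The underlying graph of $Q$ determines a symmetric bilinear form $(\ ,\ )$ on $\Z^I$ and a set $\Delta(Q)$ of positive roots (see section \ref{sec:roots}). Gabriel \cite{G} related $\Delta(Q)$ to the representations of $Q$ in the Dynkin case. The general result is due to Kac.

\begin{thm}[Kac \cite{K1,K2}]\label{thm:Kac}\quad
\begin{enumerate}[{\rm(i)}]
\item The quiver $Q$ has an indecomposable representation of dimension vector $\mu$ over $\kk$ if and only if $\mu\in\Delta(Q)$.
\item This representation is unique up to isomorphism if $\mu$ is a real root. For every root $\mu$, the indecomposable representations depend on $1-\frac12(\mu,\mu)$ parameters.
\end{enumerate}
\end{thm}

Kac's proof counts representations over finite fields. By the Krull--Schmidt theorem, the number of indecomposables is determined by the numbers of isomorphism classes, and the latter do not depend on the orientation. One may therefore make a given vertex a sink and apply the reflection functor of \cite{BGP}.

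\subsection{}
Many classification problems of linear algebra involve bilinear forms as well as linear maps. Typical examples are tuples of quadratic or alternating forms, and tuples of subspaces in an orthogonal or symplectic space. Such systems are the self-dual representations of a quiver with an involution $\theta$ which reverses the arrows. We call them $\theta$-representations. They were studied by Sergeichuk \cite{Se} as representations of mixed graphs, by Derksen and Weyman \cite{DW} as representations of symmetric quivers, and by Shmelkin \cite{Sh} as representations of signed quivers.

In finite and tame type these works describe the indecomposable objects, and Shmelkin recognized root systems of symmetrizable Cartan matrices in their dimension vectors. We know of no proof of such a description in wild type. The problem of extending Theorem \ref{thm:Kac} goes back, for mixed graphs, to Sergeichuk (see \cite{Se,HS}).

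There are two obstacles to Kac's method. First, the Krull--Schmidt theorem fails for forms over a finite field. For example, $x^2+y^2$ is equivalent to $ax^2+ay^2$ for every $a\ne0$. Second, the usual pair of reflection functors at $i$ and $\theta(i)$ is not available if $i=\theta(i)$ or if $i$ is joined to $\theta(i)$.

\subsection{}
In this paper we overcome both obstacles. To a $\theta$-quiver we attach a reflection group $W$ and a set $\tD$ of positive roots, divided into real and imaginary ones (Definition \ref{def:roots}). Loops, multiple arrows and fixed vertices are allowed.

\begin{thm}[Theorem \ref{main}]\label{intro}
Assume $\operatorname{char}\kk\ne2$. A $\theta$-quiver has an indecomposable $\theta$-representation of dimension vector $\gamma$ if and only if $\gamma\in\tD$. For a real root there is exactly one such representation, except that there are exactly two if $\gamma$ is conjugate to the simple root of a vertex carrying a single symmetric form.
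\end{thm}

For a mixed graph, $\tD$ is Kac's set of roots of the underlying graph, so Sergeichuk's problem has an affirmative answer. In this case we also find the number of parameters for roots of negative norm (Corollary \ref{cor:mixed}).

The strategy comes from Enomoto's paper \cite{E}. There, a Fourier transform between the spaces of $\theta$-representations for two orientations makes a vertex $i$ a sink, and the space is then stratified by the corank at $i$. Enomoto applied these two steps to perverse sheaves and obtained crystal bases. Young \cite{Y} studied the corresponding Hall module of functions.

We apply the same two steps to functions with values in a field of characteristic $2$. A $\theta$-representation is decomposable exactly when it has an automorphism of order two other than $-1$, and permutation modules in characteristic $2$ detect this condition (Theorem \ref{criterion}). This replaces the Krull--Schmidt theorem. At the vertices where reflection functors fail, we stratify by a pulled-back form. The fibres are varieties of flags in its radical, and the reflection corresponds to reversing the type of the flag (Theorem \ref{refl}).

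The paper is arranged as follows. Section 2 recalls the facts we need on roots and permutation modules and proves the counting criterion. Section 3 introduces $\theta$-quivers and their roots. Section 4 shows that the number of indecomposables over a finite field is invariant under changes of orientation and under $W$. Section 5 treats the fundamental region and proves the main theorem.

\begin{rem}
We comment on related work and on the scope of the result.
\begin{enumerate}[(i)]
\item Hubery \cite{Hu} extended Kac's theorem to representations invariant under an automorphism of the quiver. An automorphism preserves the direction of the arrows and gives rise to no bilinear forms, so that is a different problem.
\item We do not determine the number of parameters for a general $\theta$-quiver. The obvious guess is false, and so is the direct analogue of the positivity of Kac polynomials \cite{HLRV}. See Example \ref{exa:counter}.
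\end{enumerate}
\end{rem}

\section{Preliminaries}

\subsection{Quivers and roots}\label{sec:roots}
Let $Q=(I,\Omega)$ be a finite quiver, in which an arrow $h$ goes from $\vo(h)$ to $\vi(h)$. Let $\{\alpha_i\}$ be the standard basis of $\Z^I$, and put
\[
(\mu,\nu)=2\sum_{i\in I}\mu_i\nu_i-\sum_{h\in\Omega}\bigl(\mu_{\vo(h)}\nu_{\vi(h)}+\mu_{\vi(h)}\nu_{\vo(h)}\bigr).
\]
The Weyl group of $Q$ is generated by the reflections $\sigma_i(\mu)=\mu-(\mu,\alpha_i)\alpha_i$ at the vertices without loops. The real roots are the conjugates of these $\alpha_i$. The positive imaginary roots are the conjugates of the non-zero $\mu\in\N^I$ with connected support such that $(\mu,\alpha_i)\le0$ for all $i$. We write $\Delta(Q)$ for the set of roots in $\N^I$.

If an algebraic group acts on a constructible set $Z$, the \emph{number of parameters} of $Z$ is $\max_d(\dim Z_d-d)$, where $Z_d$ is the union of the orbits of dimension $d$.

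\begin{lem}[Kac, see \cite{KR}]\label{ineq}
Let $\gamma\in\N^I$ satisfy $(\gamma,\alpha_i)\le0$ for all $i$, and let $0\le\mu\le\gamma$. Then $(\mu,\gamma-\mu)\le0$. If equality holds, then $u_i=\mu_i/\gamma_i$ is constant on each component of the support of $\gamma$, and $(\gamma,\alpha_i)=0$ whenever $0<u_i<1$.
\end{lem}
\begin{proof}
Summing over the vertices and arrows of the support, we have
\[
(\mu,\gamma-\mu)=\sum_i\gamma_i(\gamma,\alpha_i)u_i(1-u_i)-\sum_{h\colon i\to j}\gamma_i\gamma_j(u_i-u_j)^2. \qedhere
\]
\end{proof}

Suppose that $Q$ is connected and that some $\gamma\in\N^I$ with full support is orthogonal to all $\alpha_i$. Then $Q$ is an extended Dynkin quiver, possibly a single loop, and $\gamma$ is a multiple of the indivisible root $\delta$. We recall the following facts, for $\kk$ algebraically closed (see \cite{DR,CB}).
\begin{enumerate}[(T1)]
\item If $\mu\in\Delta(Q)$, then $\mu+\delta\in\Delta(Q)$.
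\item The direct sums of indecomposables of defect zero form an exact abelian subcategory, closed under extensions, whose objects are called regular. It contains all indecomposables of dimension $n\delta$. Its indecomposable objects are uniserial in this category.
\item An indecomposable $M$ of dimension $\delta$ is contained in a unique indecomposable $M[n]$ of dimension $n\delta$. For $0\le j\le n$, the only regular subobject of $M[n]$ of dimension $j\delta$ is $M[j]$, and $M[j+1]/M[j]\cong M$.
\item Infinitely many $M$ of dimension $\delta$ are \emph{homogeneous}. This means that $M$ is simple in the regular category and that its iterated self-extensions form a category equivalent to that of finite-dimensional nilpotent $\kk[z]$-modules.
\end{enumerate}

\subsection{Permutation modules}
Let $q$ be a power of an odd prime, and let $\Lambda$ be an algebraic closure of $\F_2$. For a finite $G$-set $Y$, we denote by $\Lambda[Y]$ the $G$-module of functions $Y\to\Lambda$.

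\begin{lem}\label{fourier}
Let a finite group $G$ act linearly on a finite-dimensional $\F_q$-vector space $E$. Then $\Lambda[E]\cong\Lambda[E^*]$ as $G$-modules.
\end{lem}
\begin{proof}
Since $q$ is odd, there is a non-trivial character $\psi\colon\F_q\to\Lambda^\times$. The Fourier transform $\hat f(\xi)=\sum_x\psi(\xi(x))f(x)$ is $G$-equivariant. It is invertible because $q\ne0$ in $\Lambda$.
\end{proof}

For a vector space $R$ over $\F_q$, let $\Fl(a,b;R)$ be the set of flags $K\subset K'\subset R$ with $\dim K=a$ and $\dim R/K'=b$.

\begin{lem}\label{HL}
We have $\Lambda[\Fl(a,b;R)]\cong\Lambda[\Fl(b,a;R)]$ as $GL(R)$-modules.
\end{lem}
\begin{proof}
Both modules are obtained by Harish-Chandra induction of the trivial module from conjugate Levi subgroups. By the theorem of Dipper--Du \cite{DD} and Howlett--Lehrer \cite{HL}, over any commutative coefficient ring in which $q$ is invertible, this induction is independent of the parabolic subgroup up to isomorphism.
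\end{proof}

\subsection{Criterion for counting orbits}
Let $G$ be a finite group with a distinguished central element $-1$ of order two. We call a subgroup \emph{thin} if it contains no element of order two other than $-1$. For a finite $G$-set $Y$, let $n(Y)$ be the number of orbits with thin stabilizers.

\begin{thm}\label{criterion}
If $\Lambda[Y]\cong\Lambda[Y']$ as $G$-modules, then $n(Y)=n(Y')$.
\end{thm}

The argument is the one underlying the theory of Scott modules (cf.\ \cite{Br}).

\begin{proof}
For a $\Lambda G$-module $M$, put
\[
T(M)=\sum_P\Tr_P^G(M^P)\subset M^G,
\]
where $P$ runs over the thin $2$-subgroups and $\Tr_P^G(m)=\sum_{g\in G/P}gm$. We show that $\dim T(\Lambda[Y])=n(Y)$. Both sides are additive, so we may assume that $G$ is transitive on $Y$.

The space $\Lambda[Y]^P$ is spanned by the characteristic functions of the orbits $Py$. If $G_y$ is the stabilizer of $y$, the trace of this function is the constant function $[G_y:G_y\cap P]$. Hence $T(\Lambda[Y])$ has dimension one if some thin $2$-subgroup contains a Sylow $2$-subgroup of some $G_y$, and is zero otherwise. The first case occurs if and only if the Sylow $2$-subgroups of $G_y$ are thin, that is, if and only if $G_y$ is thin.
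\end{proof}

\section{Quivers with an Involution $\theta$}

From now on, all ground fields have characteristic $\ne2$.

\subsection{$\theta$-quivers and their representations}

\begin{dfn}
A $\theta$-quiver consists of
\begin{enumerate}[{\rm(1)}]
\item a finite quiver $Q=(I,\Omega)$,
\item involutions $\theta$ of $I$ and $\Omega$ such that $\vo(\theta(h))=\theta(\vi(h))$ for all $h$,
\item $\theta$-invariant functions $s\colon I\to\{\pm1\}$ and $t\colon\Omega\to\{\pm1\}$.
\end{enumerate}
\end{dfn}

The $\theta$-quivers of \cite{E} have $s=1$ and $t=-1$, and have neither loops nor fixed vertices.

\begin{dfn}
A $\theta$-symmetric space is a finite-dimensional $I$-graded vector space $V$ with a non-degenerate bilinear form $\langle\ ,\ \rangle$ which pairs $V_i$ only with $V_{\theta(i)}$ and satisfies $\langle u,w\rangle=s_i\langle w,u\rangle$ for $u\in V_i$. A $\theta$-representation on $V$ is a representation $x=(x_h)$ of $Q$ on $V$ such that
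\[
\langle x_{\theta(h)}w,u\rangle=t_h\langle x_hu,w\rangle\qquad(u\in V_{\vo(h)},\ w\in V_{\theta(\vi(h))}).
\]
We write $\tE_V$ for the space of these $x$, and $\tG_V$ for the group of graded isometries of $V$.
\end{dfn}

Thus $\tG_V$ is a product of general linear, orthogonal and symplectic groups. A pair of arrows $h\ne\theta(h)$ amounts to an arbitrary bilinear form on $V_{\vo(h)}\times V_{\theta(\vi(h))}$. An arrow $h=\theta(h)$ amounts to a form on $V_{\vo(h)}$, which is symmetric if $t_h=1$ and skew-symmetric if $t_h=-1$.

Isomorphisms of $\theta$-representations are required to be isometries. A non-zero $\theta$-representation $X$ is \emph{indecomposable} if it is not an orthogonal sum of two non-zero ones. Taking eigenspaces, we see that
\begin{equation}\label{eq:inv}
\begin{array}{c}
X\ne0\text{ is indecomposable if and only if}\\
-1\text{ is the only element of order two in }\Aut(X).
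\end{array}
\end{equation}

For a representation $M=(M_i,x_h)$ of $Q$, define $M^*$ by $(M^*)_i=(M_{\theta(i)})^*$, with $h$ acting by $s_{\vo(h)}t_h\,{}^tx_{\theta(h)}$. A \emph{$\theta$-structure} on $M$ is a form which makes $M$ a $\theta$-representation. It gives an isomorphism $M\cong M^*$. The sum $H(M)=M\oplus M^*$ has a natural hyperbolic $\theta$-structure. The signs $(-s,-t)$ define the same duality, and we call a $\theta$-structure for these signs an \emph{opposite structure}.

The following is the standard theory of forms in a Krull--Schmidt category.

\begin{prop}[\cite{QSS}, see also \cite{Se,DW}]\label{QSS}
Let the ground field be algebraically closed.
\begin{enumerate}[{\rm(i)}]
\item Two $\theta$-representations are isomorphic if their underlying representations are isomorphic. The decomposition into indecomposable $\theta$-representations is unique up to isomorphism.
\item The indecomposable $\theta$-representations are of two kinds. Those of the first kind are the indecomposable representations of $Q$ equipped with a $\theta$-structure. Those of the second kind are the $H(M)$, where $M$ is indecomposable and has no $\theta$-structure.
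\item An indecomposable $M$ with $M\cong M^*$ has either a $\theta$-structure or an opposite structure, but not both.
\item Let $X$ be the orthogonal sum of pairwise non-isomorphic indecomposables $X_a$ with multiplicities $r_a$. Then $\Aut(X)$ is an extension of $\prod_aK_a$ by a connected unipotent group. Here $K_a=O(r_a)$ for the first kind. For $X_a=H(M)$ of the second kind, $K_a=Sp(2r_a)$ if $M\cong M^*$, and $K_a=GL(r_a)$ otherwise.
\end{enumerate}
\end{prop}

\subsection{The roots of a $\theta$-quiver}
Put
\[
\beta_i=\begin{cases}
\alpha_i+\alpha_{\theta(i)}&(i\ne\theta(i)),\\
\alpha_i&(i=\theta(i),\ s_i=1),\\
2\alpha_i&(i=\theta(i),\ s_i=-1),
\end{cases}
\qquad \Gamma=\sum_i\Z\beta_i,\qquad \Gamma_+=\sum_i\N\beta_i.
\]
The dimension vectors of $\theta$-symmetric spaces are the elements of $\Gamma_+$. We call a vertex $i$ \emph{real} if $(\beta_i,\beta_i)>0$. A real vertex has no loop and is of one of the following types.
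\begin{enumerate}
\item[(a)] $i\ne\theta(i)$, and no arrow joins $i$ and $\theta(i)$.
\item[(b$\pm$)] $i=\theta(i)$ and $s_i=\pm1$.
\item[(c$\pm$)] $i\ne\theta(i)$, exactly one arrow $h$ joins $i$ and $\theta(i)$, and $t_h=\pm1$. Necessarily $\theta(h)=h$.
\end{enumerate}
If $i$ is not real, then $(\gamma,\beta_i)\le0$ for all $\gamma\in\Gamma_+$. If $i$ is real, we set
\[
r_i(\gamma)=\gamma-\frac{2(\gamma,\beta_i)}{(\beta_i,\beta_i)}\beta_i .
\]
In the types (a), (b), (c), this is the restriction to $\Gamma$ of $\sigma_i\sigma_{\theta(i)}$, $\sigma_i$, $\sigma_i\sigma_{\theta(i)}\sigma_i$, respectively. These elements of the Weyl group of $Q$ commute with $\theta$, and we let $W$ be the group they generate. It preserves $\Gamma$: in type (b) the arrows at $i$ come in pairs $\{h,\theta(h)\}$, so that $(\gamma,\alpha_i)$ is even.

\begin{dfn}\label{def:roots}
Let $\Pi$ consist of the $\beta_i$ for all real $i$, together with the $2\beta_i$ for $i$ of type {\rm(c$-$)}. Let $\cF$ be the set of non-zero $\gamma\in\Gamma_+$ such that $(\gamma,\beta_i)\le0$ for all $i$ and such that the support of $\gamma$ has connected image in the quotient graph $Q/\theta$. We put
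\[
\tD=\Gamma_+\cap W(\Pi\cup\cF).
\]
A root $\gamma\in\tD$ is real if it lies in $W\Pi$, and imaginary otherwise.
\end{dfn}

Let $i$ be real. A $\theta$-representation supported on $\{i,\theta(i)\}$ is a vector space in type (a), a non-degenerate form in type (b), and a possibly degenerate symmetric or skew-symmetric form in type (c). Hence the dimension vectors of the indecomposable ones are exactly the multiples of $\beta_i$ which lie in $\Pi$.

\subsection{Indecomposables over finite fields}
For $\gamma\in\Gamma$, let $N_\gamma(q)$ be the number of isomorphism classes of indecomposable $\theta$-representations of dimension $\gamma$ over $\F_q$. All isometry classes of the space $V$ are included. Let $A_\gamma(q)$ be the number of those classes which remain indecomposable over $\overline{\F}_q$. Both numbers are zero if $\gamma\notin\Gamma_+$.

\begin{lem}\label{descent}
For $\gamma\ne0$ we have
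\[
N_\gamma(q)=\sum_{d\ge1,\ \gamma/d\in\Gamma}\ \frac1d\sum_{e\mid d}\text{\rm m\"ob}(d/e)\,A_{\gamma/d}(q^e),
\]
where $\text{\rm m\"ob}$ is the M\"obius function.
\end{lem}
\begin{proof}
Let $X$ be defined over $\F_q$, and decompose it over $\overline{\F}_q$ as in Proposition \ref{QSS}(iv). The Frobenius map permutes the $X_a$. By Lang's theorem, $\Aut(X)(\F_q)$ is an extension, by a group of odd order, of a product indexed by the Frobenius orbits. An orbit of size $d$ and multiplicity $r$ contributes a group $O_r$, $Sp_{2r}$, $GL_r$ or $U_r$ over $\F_{q^d}$. Such a product has only one element of order two if and only if there is one factor and $r=1$. By \eqref{eq:inv}, $X$ is therefore indecomposable if and only if its summands over $\overline{\F}_q$ form one Frobenius orbit and have multiplicity one.

Conversely, the sum over a Frobenius orbit of size $d$ has an $\F_q$-form. Its forms are classified by the Frobenius-twisted conjugacy classes in the component group of its automorphism group. For the first kind this group is $\{\pm1\}^d$ with cyclically permuted factors, and there are two forms. For the second kind it is trivial, and there is one form.

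Let $S_\gamma$ be the set of indecomposable classes of dimension $\gamma$ over $\overline{\F}_q$, with each class of the first kind listed twice. We have shown that $A_\gamma(q)$ is the number of Frobenius fixed points in $S_\gamma$. We have also shown that $N_\gamma(q)$ is the sum over $d$ of the number of Frobenius orbits of size $d$ in $S_{\gamma/d}$. The formula follows by M\"obius inversion.
\end{proof}

\section{Fourier Transforms and Reflections}

\subsection{Change of orientation}
If we reverse the arrows in a $\theta$-stable subset of $\Omega$ and keep the signs, we obtain another $\theta$-quiver. It has the same $\Gamma$, $W$ and $\tD$.

\begin{thm}\label{orient}
The numbers $N_\gamma(q)$ and $A_\gamma(q)$ are not changed by such a reversal.
\end{thm}
\begin{proof}
Fix a $\theta$-symmetric space $V\ne0$ over $\F_q$, and write $\tE_V=E_0\oplus E_1$, where $E_1$ is the contribution of the arrows to be reversed. The reversal replaces forms on $V_i\times V_j$ by forms on $V_i^*\times V_j^*$, and it preserves the symmetry type for a fixed arrow. As $q$ is odd, the new space is isomorphic to $E_0\oplus E_1^*$ as a $\tG_V$-module. By Lemma \ref{fourier},
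\[
\Lambda[E_0\oplus E_1]\cong\Lambda[E_0\oplus E_1^*].
\]
By \eqref{eq:inv} and Theorem \ref{criterion}, the two spaces contain the same number of indecomposable orbits. Summing over the isometry classes of $V$ gives the claim for $N_\gamma$. The claim for $A_\gamma$ follows from Lemma \ref{descent}, by induction on the divisibility of $\gamma$.
\end{proof}

\subsection{Minimal triples}
Fix a sign $\epsilon$ and a vector space $U$ of dimension $m$ over any field of characteristic $\ne2$. We consider triples $(T,B,x)$, where $T$ is a finite-dimensional space, $B$ is an $\epsilon$-symmetric bilinear form on $T$, possibly degenerate, and $x\colon U\to T$ is linear. Isomorphisms of triples are the identity on $U$. We call a triple \emph{minimal} if there is no orthogonal decomposition $T=T'\oplus T''$ with $x(U)\subset T'$ and $T''\ne0$.

\begin{lem}\label{triple}
The assignment
\[
(T,B,x)\longmapsto(b,K,K')=\bigl(x^*B,\ \ker x,\ x^{-1}(\rad B)\bigr)
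\]
is a bijection from the isomorphism classes of minimal triples to the set of $(b,K,K')$, where $b$ is an $\epsilon$-symmetric form on $U$ and $K\subset K'\subset\rad b$. It is compatible with direct sums. The form $B$ is non-degenerate if and only if $K=K'$, and
\begin{equation}\label{eq:dim}
\dim T=m-\dim K+\dim(\rad b/K').
\end{equation}
\end{lem}
\begin{proof}
Put $J=x(U)$. We first show that the triple is minimal if and only if $J^\perp\subset J$. If $J^\perp\subset J$, then any $T''$ as above satisfies $T''\subset J^\perp\subset T'$, so it is zero. Conversely, let the triple be minimal. A vector of $\rad B$ outside $J$ would span such a $T''$, so $\rad B\subset J$. A non-zero non-degenerate subspace of $J^\perp$ would also give such a $T''$, so $B$ vanishes on $J^\perp$. Hence $J^\perp\subset J^{\perp\perp}=J+\rad B=J$. In particular, direct sums of minimal triples are minimal.

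Given $(b,K,K')$, choose a decomposition $U/K=(K'/K)\oplus R\oplus U_0$ in which the first two summands add up to $(\rad b)/K$. Let $T$ be the orthogonal sum
\[
T=(K'/K)\oplus(R\oplus R^*)\oplus U_0,
\]
where the three summands carry the zero form, the hyperbolic form and $b$, respectively. With the obvious map $x$, this is a minimal triple with the given invariants, and it satisfies \eqref{eq:dim}.

Now take any minimal triple with these invariants, and identify $U/K$ with $J$. Then $\rad B=K'/K$, the subspace $U_0$ is non-degenerate, and $J^\perp=(\rad b)/K$. So $R$ is equal to its own orthogonal in the non-degenerate space $U_0^\perp/\rad B$. Choosing an isotropic complement to $R$ and lifting it to $U_0^\perp$, we obtain an isomorphism with the triple constructed above.
\end{proof}

\subsection{Invariance under reflections}

\begin{thm}\label{refl}
Let $i$ be a real vertex, and let $\gamma\in\Gamma\setminus\Z\beta_i$. Then
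\[
N_{r_i\gamma}(q)=N_\gamma(q),\qquad A_{r_i\gamma}(q)=A_\gamma(q).
\]
\end{thm}
\begin{proof}
By Lemma \ref{descent}, it is enough to treat $N_\gamma$. Put $I'=I\setminus\{i,\theta(i)\}$. The vectors $\gamma$ and $r_i\gamma$ have the same non-zero restriction to $I'$, and we may assume that it is non-negative.

In types (a) and (c), Theorem \ref{orient} allows us to assume that every arrow between $I'$ and $i$ ends at $i$. In type (c) we may also assume that the fixed arrow goes from $i$ to $\theta(i)$. In type (b) we make no change. In all three types, each pair $\{h,\theta(h)\}$ joining $I'$ to $\{i,\theta(i)\}$ now contains exactly one arrow ending at $i$.

Fix a $\theta$-symmetric $I'$-graded space $V'$ over $\F_q$ of dimension $\gamma|_{I'}$. Put $G=\tG_{V'}$, $E'=\tE_{V'}$ and
\[
U=\bigoplus_{h\colon j\to i,\ j\in I'}V'_j,\qquad m=\dim U.
\]
The group $G$ acts on $E'$ and $U$. The common coordinate of $r_i\gamma$ at $i$ and $\theta(i)$ is
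\begin{equation}\label{eq:ri}
(r_i\gamma)_i=\begin{cases}m-\gamma_i&\text{in type (a)},\\ 2m-\gamma_i&\text{in types (b) and (c)}.\end{cases}
\end{equation}

A $\theta$-representation extending $V'$ consists of a point of $E'$, a space $V_i$ and a linear map $x\colon U\to V_i$. In type (b) the space $V_i$ carries in addition a non-degenerate $s_i$-symmetric form. In type (c) it carries an arbitrary $t_h$-symmetric form, where $h$ is the fixed arrow.

We call the $\theta$-representation \emph{reduced} if it has no non-zero orthogonal summand supported on $\{i,\theta(i)\}$. In type (a) this means that $x$ is surjective. In types (b) and (c) it means that the triple is minimal. By Lemma \ref{triple}, the isomorphism classes of reduced $\theta$-representations of dimension $\gamma$ whose $I'$-part is isometric to $V'$ correspond to the $G$-orbits on the set $Y_\gamma=E'\times Z_\gamma$, where
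\[
Z_\gamma=\begin{cases}
\Fl(m-\gamma_i,\gamma_i;U)&\text{in type (a)},\\[1ex]
\displaystyle\bigsqcup_b\ \bigsqcup_{\substack{c'-c=\gamma_i-m\\ c+c'=\dim\rad b}}\Fl(c,c';\rad b)&\text{in type (b)},\\[4ex]
\displaystyle\bigsqcup_b\ \bigsqcup_{c'-c=\gamma_i-m}\Fl(c,c';\rad b)&\text{in type (c)}.
\end{cases}
\]
Here $b$ runs over the forms on $U$ of the relevant symmetry. These sets are empty if $\gamma_i<0$.

Every indecomposable of dimension $\gamma$ is reduced, because $V'\ne0$. We claim that the reduced $\theta$-representation $X$ attached to $y\in Y_\gamma$ is indecomposable if and only if $G_y$ is thin. If $X=X_1\oplus X_2$ is a non-trivial orthogonal decomposition, both summands have a non-zero $I'$-part. So the element acting as $1$ on $X_1$ and as $-1$ on $X_2$ restricts to an element of order two of $G_y$, different from $-1$. Conversely, the eigenspaces of such an element decompose $V'$, $U$ and the datum $y$. As the correspondence is compatible with direct sums, they decompose $X$. This proves the claim. Consequently
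\[
N_\gamma(q)=\sum_{V'}n(Y_\gamma),
\]
where $V'$ runs over the isometry classes.

By \eqref{eq:ri}, the set $Z_{r_i\gamma}$ is obtained from $Z_\gamma$ by interchanging the two numerical arguments of each $\Fl$. In type (a), Lemma \ref{HL} immediately gives $\Lambda[Z_\gamma]\cong\Lambda[Z_{r_i\gamma}]$. In types (b) and (c), choose one form $b$ in each $G$-orbit. Its stabilizer $G_b$ acts on the flags through $GL(\rad b)$, so Lemma \ref{HL} gives isomorphisms of $G_b$-modules. Inducing them to $G$, we again obtain $\Lambda[Z_\gamma]\cong\Lambda[Z_{r_i\gamma}]$.

Tensoring with $\Lambda[E']$ gives $\Lambda[Y_\gamma]\cong\Lambda[Y_{r_i\gamma}]$. Theorem \ref{criterion} now completes the proof.
\end{proof}

In type (a), the last step is the familiar castling transformation \cite{SK}. In types (b) and (c), the argument gives an equality of numbers but no bijection between the indecomposables.

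\section{The Dimension Vectors of Indecomposables}

\subsection{The fundamental region}
In this subsection the ground field $\kk$ is algebraically closed.

\begin{prop}\label{fund}
Every $\gamma\in\cF$ is the dimension vector of an indecomposable $\theta$-representation. If $(\gamma,\gamma)\ne0$, or if $\gamma$ is indivisible in $\Gamma$, then a general point of $\tE_V$ with $\dim V=\gamma$ is indecomposable.
\end{prop}
\begin{proof}
We may assume that $\gamma$ has full support. Note that $(\gamma,\alpha_i)\le0$ for all $i$.

\emph{Step 1: the general point.}
Let $V=V^1\oplus V^2$ be an orthogonal decomposition with non-zero dimension vectors $\gamma^1,\gamma^2\in\Gamma_+$. The off-diagonal part of an element of $\tE_V$ is determined by its block from $V^1$ to $V^2$, and this block is arbitrary. The same holds in $\Lie\tG_V$. Hence the subset $\tG_V\cdot(\tE_{V^1}\oplus\tE_{V^2})$ of $\tE_V$ has codimension at least
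\[
\sum_{h}\gamma^1_{\vo(h)}\gamma^2_{\vi(h)}-\sum_i\gamma^1_i\gamma^2_i=-\tfrac12(\gamma^1,\gamma^2).
\]
The equality uses the $\theta$-invariance of $\gamma^1$ and $\gamma^2$. The decomposable points form a finite union of such subsets.

By Lemma \ref{ineq} we have $(\gamma^1,\gamma^2)\le0$. Suppose that equality holds. The function $u_i=\gamma^1_i/\gamma_i$ is then $\theta$-invariant and constant on the components of $Q$. Since $Q/\theta$ is connected, it is a constant $u$ with $0<u<1$. So $\gamma$ is divisible in $\Gamma$, and $(\gamma,\alpha_i)=0$ for all $i$. This proves the second assertion.

It remains to treat the case where $(\gamma,\alpha_i)=0$ for all $i$. If $Q$ has two components, they are interchanged by $\theta$. We may then take $H(M)$, where $M$ is an indecomposable representation of one component with the required dimension. Otherwise $Q$ is extended Dynkin, $\theta\delta=\delta$ and $\gamma=n\delta$. The duality changes the sign of the defect, so it preserves regular representations.

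\emph{Step 2: $n=2k+1$.}
In this case $\delta\in\Gamma$, and Step 1 gives an indecomposable $\theta$-representation $X$ of dimension $\delta$.

Suppose that $X$ is of the second kind. Then $\delta=\mu+\theta\mu$ for some $\mu\in\Delta(Q)$, and $\mu\ne\theta\mu$ because $\delta$ is indivisible in $\Z^I$. By (T1), there is an indecomposable $M$ of dimension $\mu+k\delta$. This vector is not $\theta$-invariant, so $H(M)$ is indecomposable. Its dimension is $n\delta$.

Suppose that $X$ is an indecomposable representation $M$ with a $\theta$-structure. Since $M[n]$ has the quotient $M$, its dual contains $M^*\cong M$. By (T3) we have $M[n]^*\cong M[n]$, so $M[n]$ has a $\theta$-structure or an opposite structure. The orthogonal of $M[k]$ for this structure is the kernel of $M[n]\to M[k]^*$. It is regular of dimension $(k+1)\delta$, and is therefore $M[k+1]$. Thus $M\cong M[k+1]/M[k]$ inherits a structure for the same signs. By Proposition \ref{QSS}(iii), the structure on $M[n]$ is a $\theta$-structure.

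\emph{Step 3: $n=2k$.}
If $M[k]$ has no $\theta$-structure for some homogeneous $M$, we take $H(M[k])$. So assume that $M[k]$ has a $\theta$-structure for every homogeneous $M$. Then $M^*\cong M$ for all of them. By (T4), for one of the two choices of signs $\pm(s,t)$, infinitely many homogeneous $M$ have a structure.

Let $V$ be the space of dimension $\delta$ for these signs, with representation space $E$ and isometry group $G$. Then $E$ contains infinitely many orbits with finite stabilizers, so $\dim E>\dim G$. Choose a point $x\in E$ representing a homogeneous $M$, and choose $y\in E$ outside $[\Lie G,x]$.

The spaces $E$ and $\Lie G$ are the fixed spaces of involutions on the space of all representations of $Q$ on $V$ and on $\bigoplus_i\mathfrak{gl}(V_i)$. The map $a\mapsto[a,x]$ intertwines these involutions. By averaging, $y$ does not lie in $[\bigoplus_i\mathfrak{gl}(V_i),x]$ either. Thus $y$ defines a non-split self-extension of $M$.

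For $r\ge1$, consider $V\otimes\kk[\eta]/(\eta^r)$ with the arrows acting by $x+\eta y$. Extend the form $\kk[\eta]$-bilinearly and take the coefficient of $\eta^{r-1}$. This gives a structure for the chosen signs. The filtration by powers of $\eta$ has all its subquotients isomorphic to $M$, and any two consecutive ones form a non-split extension. Under the equivalence in (T4), the operator $z$ is therefore triangular with non-zero entries next to the diagonal. So this representation is $M[r]$.

Taking $r=k$ and using Proposition \ref{QSS}(iii), we see that the chosen signs are $(s,t)$. Taking $r=2k$ then gives an indecomposable $\theta$-representation of dimension $n\delta$.
\end{proof}

\subsection{Main Theorem}

\begin{thm}\label{main}
Let $\kk$ be an algebraically closed field of characteristic $\ne2$, and consider any $\theta$-quiver.
\begin{enumerate}[{\rm(i)}]
\item There is an indecomposable $\theta$-representation of dimension $\gamma$ over $\kk$ if and only if $\gamma\in\tD$.
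\item Let $\gamma\in\tD$ be real. If $\gamma\in W\beta_i$ with $i$ of type {\rm(c$+$)}, there are exactly two such representations up to isomorphism, one of each kind. Otherwise there is exactly one.
\end{enumerate}
\end{thm}
\begin{proof}
(i) First let $\kk=\overline{\F}_p$, and let $D$ be the set of dimension vectors of indecomposable $\theta$-representations. A vector $\gamma$ lies in $D$ if and only if $A_\gamma(q)\ne0$ for some power $q$ of $p$. By Theorem \ref{refl}, $r_i$ preserves $D\setminus\Z\beta_i$, and it acts by $-1$ on $\Z\beta_i$. Hence $D\cup(-D)$ is stable under $W$. It contains $\Pi$, and it contains $\cF$ by Proposition \ref{fund}. Therefore $\tD\subset D$.

Conversely, let $\gamma\in D$. We argue by induction on $\sum_j\gamma_j$. The support of $\gamma$ is connected in $Q/\theta$. So either $\gamma\in\cF$, or $(\gamma,\beta_i)>0$ for some $i$, which must be real. In the second case, if $\gamma$ is a multiple of $\beta_i$, then $\gamma\in\Pi$. If it is not, then $r_i\gamma$ is a smaller element of $D$. In every case $\gamma\in\tD$.

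For fixed $\gamma$, the existence of an indecomposable is expressed, through \eqref{eq:inv}, by a first-order sentence in the language of fields. We have determined its truth value over $\overline{\F}_p$ for every odd $p$, and this value does not depend on $p$. By the Lefschetz principle it is the same over every algebraically closed field of characteristic $\ne2$.

(ii) Write $\gamma=w\gamma^0$, where $w\in W$ and $\gamma^0\in\Pi$ is a multiple of $\beta_i$. An indecomposable of the first kind can exist only if $\gamma^0$ is a root of $Q$. One of the second kind comes from a root $w\mu$ of $Q$ with $\mu+\theta\mu=\gamma^0$. Such a $\mu$ is positive and supported on $\{i,\theta(i)\}$. All the roots involved are real, so by Theorem \ref{thm:Kac} each belongs to a unique indecomposable representation of $Q$. The possibilities are as follows, with $\mu$ listed up to $\theta$.
\[
\begin{array}{c|c|c|c}
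\text{type of }i&\gamma^0&\gamma^0\in\Delta(Q)&\mu\\ \hline
\text{(a)}&\beta_i&\text{no}&\alpha_i\\
\text{(b$+$)}&\alpha_i&\text{yes}&\text{none}\\
\text{(b$-$)}&2\alpha_i&\text{no}&\alpha_i\\
\text{(c$-$)}&2\beta_i&\text{no}&\beta_i\\
\text{(c$\pm$)}&\beta_i&\text{yes}&\alpha_i
\end{array}
\]
In the first four rows there is at most one indecomposable by Proposition \ref{QSS}, and hence exactly one by (i).

In the last row there is exactly one of the second kind. Let $M$ be the indecomposable representation of $Q$ of dimension $\gamma$. The only candidate for an indecomposable $\theta$-representation of dimension $2\gamma$ is $H(M)$. So $M$ has a $\theta$-structure if and only if $2\gamma\notin\tD$. Since $\tD\cup(-\tD)$ is $W$-stable, this is equivalent to $2\beta_i\notin\tD$, which holds exactly in type (c$+$).
\end{proof}

A \emph{mixed graph} is a finite graph with vertex set $J$, loops allowed, in which each edge is marked either as a linear map $V_i\to V_j$ or as a bilinear form on $V_i\times V_j$. Its Tits form is
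\[
\chi(z)=\sum_{i\in J}z_i^2-\sum_{\text{edges }\{i,j\}}z_iz_j .
\]

\begin{cor}\label{cor:mixed}
Let $\kk$ be as in Theorem \ref{main}, and consider a mixed graph.
\begin{enumerate}[{\rm(i)}]
\item The dimension vectors of its indecomposable representations are the positive roots of the underlying graph in the sense of Kac. For a real root the indecomposable representation is unique.
\item Let $z$ be a positive root with $\chi(z)<0$, and let $z^0$ be a conjugate of $z$ in the fundamental region. If every cycle in the support of $z^0$ contains an even number of forms, the indecomposables of dimension $z$ depend on $1-\chi(z)$ parameters. Otherwise they depend on $-\chi(z)$ parameters.
\end{enumerate}
\end{cor}
\begin{proof}
Put $I=J\sqcup\theta(J)$ and $s=t=1$. A linear map gives a pair of arrows $i\to j$ and $\theta(j)\to\theta(i)$. A form gives a pair of distinct arrows $i\to\theta(j)$ and $j\to\theta(i)$. The representations of the mixed graph are the $\theta$-representations of this $\theta$-quiver. For $\gamma=\sum_{i\in J}z_i\beta_i$ we have $(\gamma,\gamma)=4\chi(z)$. The real vertices are those without loops in the mixed graph, and they are of type (a). So (i) follows from Theorem \ref{main}.

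For (ii), note that $\tG_V=\prod_{i\in J}GL(V_i)$ is connected. By the Lang--Weil estimates, the number of parameters in characteristic $p$ is $\limsup_q\log A_\gamma(q)/\log q$, where $q$ runs over the powers of $p$. It is $W$-invariant by Theorem \ref{refl}. By constructibility, the same holds in characteristic zero. We may thus assume that $z=z^0$ and that $z$ has full support.

The condition on cycles holds if and only if $Q$ has two components, and then Theorem \ref{thm:Kac} applies to one of them. So let $Q$ be connected. By Proposition \ref{fund}, the number of parameters is at least $\dim\tE_V-\dim\tG_V=-\chi(z)$.

Indecomposables of the second kind come from roots $\mu$ with $\mu+\theta\mu=\gamma$. We have $(\mu,\theta\mu)=2\chi(z)-(\mu,\mu)$. This number is even, and it is negative by Lemma \ref{ineq}. So these indecomposables depend on at most
\[
1-\tfrac12(\mu,\mu)=1-\chi(z)+\tfrac12(\mu,\theta\mu)\le-\chi(z)
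\]
parameters.

For the first kind, the identity component of the stabilizer is unipotent. Hence the number of parameters is at most
\[
\dim\{(x,u)\in\tE_V\times\tG_V\mid u\text{ is unipotent},\ ux=x\}-\dim\tG_V .
\]
This equals $\max_u(\dim\tE_V^u-\dim C(u))$, where $C(u)$ is the centralizer of $u$. Let $\lambda^1,\lambda^2,\dots\in\N^J$ be the vectors of column lengths of the Jordan types of $u$, so that $\sum_k\lambda^k=z$. Then
\[
\dim\tE_V^u-\dim C(u)=-\sum_k\chi(\lambda^k).
\]
By Lemma \ref{ineq}, applied to the underlying graph and to each $\lambda^k$, this is at most $-\chi(z)$.
\end{proof}

\begin{exa}
Consider subspaces of dimensions $d_1,\dots,d_l$ in an orthogonal or symplectic space of dimension $n>0$. The $\theta$-quiver is a star with a fixed centre and $2l$ arms of length one, and it is wild for $l\ge3$. In an indecomposable $\theta$-representation with $n>0$, the maps to the centre are injective. The reflections are
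\[
d_j\longmapsto n-d_j,\qquad n\longmapsto2\sum_jd_j-n .
\]
By Theorem \ref{main}, an orthogonally indecomposable configuration exists if and only if these operations transform $(n;d_1,\dots,d_l)$ into one of the following:
\begin{itemize}
\item a unit vector $(0;0,\dots,1,\dots,0)$;
\item $(1;0,\dots,0)$ in the orthogonal case, or $(2;0,\dots,0)$ in the symplectic case;
\item a non-negative vector with $n>0$ and $2\max_jd_j\le n\le\sum_jd_j$, where $n$ is even in the symplectic case.
\end{itemize}
For instance, three lines in an orthogonal space can form an indecomposable configuration exactly when $1\le n\le5$.
\end{exa}

\begin{exa}\label{exa:counter}
(i) Consider $l\ge3$ skew-symmetric forms on a plane. The dimension vector lies in $\cF$, and the indecomposables are parametrized by $\mathbb{P}^{l-1}$, whereas $\dim\tE_V-\dim\tG_V=l-4$. So the formula of Corollary \ref{cor:mixed}(ii) does not extend to all $\theta$-quivers.

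(ii) Consider two self-adjoint operators on an orthogonal plane. Over $\overline{\F}_q$, their trace-free parts are two vectors in an orthogonal plane, taken up to isometry. The pair is indecomposable if and only if these vectors span either the plane or an isotropic line. In the first case the classes are given by the non-degenerate Gram matrices, and in the second case by the points of $\mathbb{P}^1$. All of them are of the first kind. Including the two traces, we obtain
\[
A_\gamma(q)=2q^2\bigl((q^3-q^2)+(q+1)\bigr)=2(q^5-q^4+q^3+q^2).
\]
In contrast with the Kac polynomials of ordinary quivers, this polynomial has a negative coefficient.
\end{exa}

\end{document}
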